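\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{asmp}[thm]{Assumption}
\newtheorem{bems}[thm]{Remarks}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\B}{\mathbf B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\Tc}{T_{\mathrm c}}
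\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E^{\mathrm{GL}}}
\newcommand{\EGL}{E^{\mathrm{GL}}}
\newcommand{\FB}{F^{\mathrm{BCS}}}
\newcommand{\Fn}{F^{\mathrm n}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O_2}
\newcommand{\kk}{\mathsf k}
\newcommand{\yy}{\mathsf y}

\title{Microscopic Derivation of Ginzburg--Landau Theory\\
with Optimal Error\\ and with a Self-Generated Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bardeen--Cooper--Schrieffer (BCS) functional near its critical temperature in electric and magnetic fields of strength $h^2$. We show that its free energy per unit volume equals the Ginzburg--Landau energy, a quantity of order $h^4$, up to an error $O(h^6)$ that is uniform in the size of the sample. For a homogeneous field $B$ this lowers the relative error $B^{1/12}$ of Deuchert, Hainzl and Maier to $B$. We also prove that there is a single critical temperature, that it is given exactly by the linear theory, and that superconductivity persists down to zero temperature. Finally, we minimize over the magnetic field as well. If the coefficient of the field energy is large enough, this yields the full Ginzburg--Landau functional, with a field energy corrected by Landau's susceptibility.
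\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}

Superconductivity has two classical descriptions. The theory of Ginzburg and Landau (GL) from 1950 \cite{GL} is macroscopic, and its unknowns are an order parameter and a magnetic field. The theory of Bardeen, Cooper and Schrieffer (BCS) from 1957 \cite{BCS} is microscopic and rests on the pairing of electrons. Gor'kov \cite{Gor} argued that the former is a limit of the latter near the critical temperature.

The first proof is due to Frank, Hainzl, Seiringer and Solovej \cite{FHSS1}. For fields of strength $h^2$ that vary on the scale $h^{-1}$ and carry no flux through the unit cell, they showed that the BCS free energy per unit volume equals $h^4(\EGL+R)$ with $R\to0$ as $h\to0$. In \cite{FHSS2} they computed the shift of the critical temperature. A homogeneous field $B=h^2$ was treated in the linearized theory by Frank, Hainzl and Langmann \cite{FHL}, and in the nonlinear theory by Deuchert, Hainzl and Maier \cite{DHM1}, who obtained
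\begin{equation}\label{old}
-CB^{1/12}\le R\le CB .
\end{equation}
Their subsequent work \cite{DHM2} covers general fields and interactions without a sign, with $-Ch^{1/6}\le R\le Ch$. Recently, Frank, Hainzl and Ou Yang \cite{FHO} related the critical points of the two theories in the absence of fields.

In these derivations of GL theory the cell has a fixed macroscopic size and the magnetic field is prescribed. The results on the critical temperature leave open a window of temperatures around the transition and, for nonzero flux, the temperatures near zero. The problem of a self-consistent field is raised in \cite[Section~1.3]{DHM1}. Vortex lattices for the corresponding microscopic equations are studied by Chenn and Sigal \cite{CS}, but we are not aware of a derivation of GL theory in that setting.

We address these points in three theorems. The first gives $|R|\le Ch^2$ for every cell. The second closes both temperature gaps. The third derives the GL functional with the magnetic field as a variable. The main new ingredient is a set of pointwise bounds for BCS minimizers, which require only local $L^2$-control of the magnetic field.

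\subsection{Gauge-periodic samples}

Let $\cL\subset\R^3$ be any lattice and let $Q$ be its Voronoi cell. We consider a real periodic potential $W$ with $\|W\|_\infty\le\frac12$ and a vector potential
\begin{equation}\label{A}
A(x)=\tfrac12\,\mathbf b\wedge x+A_{\rm per}(x),\qquad
\mathbf b\cdot(\lambda\wedge\lambda')\in2\pi\Z\quad(\lambda,\lambda'\in\cL),
\end{equation}
with a periodic $A_{\rm per}\in C^1$. For a chemical potential $\mu\in\R$ and $p=-\ii\nabla$ we put
\[
\B=\curl A,\qquad \pi=p+A,\qquad \Pi=p+2A,\qquad \hh=\pi^2+W-\mu .
\]
Periodic functions are measured with the two averaged norms
\[
\|f\|_q=\Bigl(\fint_Q|f|^q\Bigr)^{1/q}\ \le\ [f]_q=\sup_{x}\Bigl(\fint_{|y-x|\le1/h}|f(y)|^q\dd y\Bigr)^{1/q}.
\]
We call the fields \emph{$h$-weak} if $[\B]_2\le h^2$ and $\|W\|_\infty\le h^2$. The first condition says that the integral of $|\B|^2$ over any ball of radius $1/h$ is at most $4\pi h/3$. Hence $h$-weak fields are $h'$-weak for all $h'\ge h$.

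\subsection{The BCS functional}

A state is an operator $0\le\Gamma=\bigl(\begin{smallmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{smallmatrix}\bigr)\le1$ on $L^2(\R^3)\oplus L^2(\R^3)$. It is \emph{admissible} if $\Tr[(1+\pi^2)\gamma]<\infty$ in the sense of forms and if, for $\lambda\in\cL$,
\begin{equation}\label{per}
\gamma(x,y)=\e^{\frac\ii2\mathbf b\cdot(\lambda\wedge r)}\gamma(x+\lambda,y+\lambda),\qquad
\alpha(x,y)=\e^{\ii\mathbf b\cdot(\lambda\wedge X)}\alpha(x+\lambda,y+\lambda).
\end{equation}
Here $\Tr$ is the trace per unit volume, $X=\frac{x+y}2$ and $r=x-y$. The symmetric kernels that transform like $\alpha$ form a Hilbert space $\cS^2$ with norm $\|\alpha\|_2^2=\fint_Q\dd X\int\dd r\,|\alpha|^2$. The interaction $V$ acts on it by multiplication with $V(r)$. The BCS functional is
\[
\cF_T(\Gamma)=\cF_T^0(\Gamma)-\langle\alpha,V\alpha\rangle,\qquad
\cF^0_T(\Gamma)=\Tr[\hh\gamma]+T\Tr[\Gamma\ln\Gamma].
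\]
Let $\Fn(A,W,T)$ be its infimum over states with $\alpha=0$. For $T>0$ this equals $-T\Tr\ln(1+\e^{-\hh/T})$ and is attained only by the normal state $\Gamma_0$, with $\gamma_0=(1+\e^{\hh/T})^{-1}$. We define
\[
\FB(T)=\inf\{\cF_T(\Gamma):\Gamma\text{ admissible}\}-\Fn(A,W,T).
\]
The linearized theory is expressed through the functions
\[
K_T(E)=\frac E{\tanh\frac E{2T}},\qquad
\Xi_T(E,E')=\frac{\tanh\frac E{2T}+\tanh\frac{E'}{2T}}{E+E'}
\]
and the bounded operator $L_T=\Xi_T(\hh_x,\hh_y)$ on $\cS^2$. We say that the normal state is \emph{linearly unstable} if $L_T^{-1}-V\not\ge0$, that is, if the following form takes a negative value:
\begin{equation}\label{Q}
\cQ_T(\Delta)=\langle\Delta,(L_T-L_TVL_T)\Delta\rangle .
\end{equation}

\subsection{The translation-invariant BCS functional}

Without an argument, $K_T$ stands for $K_T(p^2-\mu)$.

\begin{asmp}\label{asm}
The potential $V$ is real and radial, and $(1+|\cdot|^2)V\in L^\infty(\R^3)$. There is $\Tc>0$ such that the operator $K_{\Tc}-V$ on $L^2(\R^3)$ is nonnegative and has a one-dimensional kernel.
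\end{asmp}

No sign is imposed on $V$. In \cite{DHM1,DHM2} the spectral condition is worded for even functions. It is applied there to $x\mapsto\alpha(x,y)$, which has no parity (see \cite[Section~5.1]{DHM1}), and we therefore state it on the whole space. The kernel is spanned by a real, radial, normalized function $\alpha_*$, and $|\alpha_*(r)|\le C\e^{-c|r|}$, see Appendix~\ref{app}. We put $t_*=V\alpha_*$.

The number $\Tc$ is the critical temperature without fields. In particular, for $A=0$, $W=0$ and $0\le T<\Tc$ there is a translation-invariant state with $\cF_T(\Gamma)<\Fn(0,0,T)$; see \cite[Theorem~1]{HHSS} and \cite[Section~1.4]{DHM1}.

\subsection{The Ginzburg--Landau functional}

A function is \emph{gauge-periodic} if $\Psi(X)=\e^{\ii\mathbf b\cdot(\lambda\wedge X)}\Psi(X+\lambda)$ for $\lambda\in\cL$. For such $\Psi\in H^1_{\rm loc}$ and $\tau\in\R$ let
\[
\cE_\tau(\Psi)=\fint_Q\Lambda_0|\Pi\Psi|^2+(\Lambda_1W-\Lambda_2\tau)|\Psi|^2+\Lambda_3|\Psi|^4,
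\qquad \EGL(\tau)=\inf_\Psi\cE_\tau(\Psi).
\]
To define the coefficients, we keep $\hat t_*(p)=\int\e^{-\ii p\cdot r}t_*(r)\dd r$ fixed and set
\[
I(T,\mu,q)=\int\frac{\dd p}{(2\pi)^3}\,\hat t_*(p)^2\;\Xi_T\bigl((p+\tfrac q2)^2-\mu,(p-\tfrac q2)^2-\mu\bigr).
\]
Sums over $\omega$ always run over the Matsubara frequencies $\pi T(2\Z+1)$. At $T=\Tc$ and $q=0$ we define
\begin{equation}\label{coef}
\begin{gathered}
\Lambda_0=-\tfrac16\nabla_q^2I,\qquad \Lambda_1=\partial_\mu I,\qquad \Lambda_2=-\Tc\,\partial_TI,\\
\Lambda_3=4\Tc\sum_\omega\int\frac{\dd p}{(2\pi)^3}\frac{\hat t_*(p)^4}{(\omega^2+(p^2-\mu)^2)^2}.
\end{gathered}
\end{equation}
The numbers $\Lambda_0,\Lambda_2,\Lambda_3$ are those of \cite[Sections~3.2 and 4.4]{DHM1}, where they are shown to be positive. We have $\EGL(\tau)<0$ if and only if $\tau$ exceeds
\[
\tau_{\rm c}=\Lambda_2^{-1}\inf\spec(\Lambda_0\Pi^2+\Lambda_1W),
\]
the spectrum being taken on gauge-periodic functions.

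\subsection{Main results}

We begin with the free energy.

\begin{bigthm}\label{T1}
Let Assumption~\ref{asm} hold. There are $C,h_0>0$, depending only on $V$ and $\mu$, such that for $0<h\le h_0$, every lattice, all $h$-weak fields and $T=\Tc(1-\tau)$ with $|\tau|\le h^2$,
\begin{equation}\label{main}
\EGL(\tau+Ch^4)\le\FB(T)\le\EGL(\tau-Ch^4).
\end{equation}
In particular, $|\FB(T)-\EGL(\tau)|\le Ch^6$. The Cooper pair wave function of every minimizer has the form
\[
\alpha(x,y)=\e^{\ii\phi(x,X)+\ii\phi(y,X)}\,\alpha_*(r)\Psi(X)+\sigma(x,y),
\]
where $\phi(x,y)$ is the integral of $A$ along the segment from $x$ to $y$, and
\[
\|\Psi\|_\infty\le Ch,\qquad\|\sigma\|_2\le Ch^2\|\Psi\|_2,\qquad\cE_\tau(\Psi)\le\EGL(\tau)+Ch^6 .
\]
\end{bigthm}

The next result determines the phase of the system at every temperature.

\begin{bigthm}\label{T2}
Let Assumption~\ref{asm} hold. There are $C,h_0>0$, depending only on $V$ and $\mu$, with the following property. Let $0<h\le h_0$, let the fields be $h$-weak, and let $|\lambda|\ge1/h$ for all $\lambda\in\cL\setminus\{0\}$. Then there is a number $T_*$ with $|T_*-\Tc(1-\tau_{\rm c})|\le Ch^4$ such that:
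\begin{enumerate}[(a)]
\item If $0\le T<T_*$, then $\FB(T)<0$.
\item If $T\ge T_*$, then $\Gamma_0$ is the only minimizer of $\cF_T$.
\item $T_*$ is the supremum of the temperatures at which $\Gamma_0$ is linearly unstable.
\item If $\Tc/2\le T<T_*$, then every minimizer obeys $\|\alpha\|_2^2\le C(T_*-T)$.
\end{enumerate}
\end{bigthm}

In the last result the magnetic field is a variable. Fix a lattice $\cL_1$ and a vector $\mathbf b_1$ that satisfy the flux condition in \eqref{A}. Let $\mathcal A_h$ be the set of all vector potentials \eqref{A} with $\cL=h^{-1}\cL_1$ and $\mathbf b=h^2\mathbf b_1$.

\begin{bigthm}\label{T3}
Let Assumption~\ref{asm} hold and let $W=0$. There is $\kappa_0$, depending only on $V$ and $\mu$, such that for fixed $\kappa\ge\kappa_0$ and $D\in\R$, and for $T=\Tc(1-Dh^2)$ with $h\to0$,
\begin{multline*}
\inf_{A\in\mathcal A_h,\,\Gamma}\bigl\{\cF_T(\Gamma)+\kappa\|\curl A\|_2^2\bigr\}-\Fn(0,0,T)\\
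=h^4\inf_{A\in\mathcal A_1,\,\psi}\bigl\{\cE_D(\psi)+(\kappa+\chi_{\Tc})\|\curl A\|_2^2\bigr\}+O(h^6),
\end{multline*}
where
\[
\chi_T=\frac1{48\pi^2}\int_\R\frac{\dd s}{1+\e^{(s^2-\mu)/T}} .
\]
\end{bigthm}

\begin{bems}\label{rems}
\begin{enumerate}[(a)]
\item In the setting of \cite{DHM1} we have $\B=Be_3$, $W=0$ and $\tau=DB$, and the phase in Theorem~\ref{T1} vanishes. The choice $h^2=(1+|D|)B$ replaces \eqref{old} by
\[
|R|\le C(1+|D|)^3B .
\]
This holds for $|D|$ up to a small multiple of $1/B$, that is, in a fixed neighborhood of $(B,T)=(0,\Tc)$. It also holds for any number of flux quanta per cell, and hence in the thermodynamic limit. For minimizers the bound $\|\sigma\|_2^2\le CB^{11/6}$ of \cite{DHM1} becomes $CB^3$. The error in the critical temperature becomes $B^2$, compared with $B^{13/12}$ in \cite{DHM1} and $B^{5/4}$ for the linear problem in \cite{FHL}.

\item The fields of \cite{DHM2} are $Ch$-weak. Hence both bounds on $R$ in that work improve to $|R|\le Ch^2$, and no bounds on derivatives of $\B$ or $W$ are needed. Theorem~\ref{T2}\,(a) removes the restriction $T\ge T_0>0$, which was expected to be technical in \cite{FHL,DHM1,DHM2}, from the results for the BCS functional.

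\item The error $Ch^4$ in \eqref{main} and in Theorem~\ref{T2} cannot be replaced by $o(h^4)$. Indeed, for $A=0$ and a constant $W=w$ the transition occurs at $\Tc(\mu-w)$, by \cite{HHSS} and \eqref{ent} below, while $\tau_{\rm c}$ is linear in $w$. An error $o(h^4)$ would therefore force $\Tc''(\mu)=0$. For $V=\e^{-r^2}$, Assumption~\ref{asm} holds for all $\mu>0$, by \cite[Theorem~3]{HHSS} and the Perron--Frobenius theorem in Fourier space, and $\Tc(\mu)$ is smooth by perturbation theory. It tends to zero as $\mu\to\infty$, because $\|V^{1/2}K_T^{-1}V^{1/2}\|\le C\|\widehat{V^{1/2}}*K_T^{-1}\|_\infty\to0$ for fixed $T$. A positive function with this property is not affine. We do not compute the next coefficient for a homogeneous field.

\item The number $\chi_T$ is the coefficient of Landau diamagnetism; see \cite{ANB} for constant fields. Since the mean field is fixed, replacing $\curl A$ by $\curl A-h^2H$ with a constant applied field $H$ only adds a constant in Theorem~\ref{T3}.

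\item We point out two limitations. The decomposition of $\alpha$ is proved for minimizers, while that of \cite{DHM1} also covers approximate minimizers. In Theorem~\ref{T3} the error depends on $\cL_1$, $\mathbf b_1$, $D$ and $\kappa$, and we do not know whether the condition $\kappa\ge\kappa_0$ can be dropped. It serves to exclude fields that are strong or vary on the microscopic scale.
\end{enumerate}
\end{bems}

\subsection{Organization of the paper and strategy of proof}

Section~\ref{S2} fixes notation and recalls two known inequalities. In Section~\ref{S3} we state the properties of a class of Gibbs states and deduce the upper bound in \eqref{main}. They are proved in Section~\ref{S4} by the phase approximation of \cite{Ne,FHL,DHM1,DHM2}. We arrange it as an exact identity whose remainder is quadratic in the $L^2$-norm of $\B$.

Section~\ref{S5} is the core of the paper. The loss in \eqref{old} stems from a momentum cutoff for $\Psi$, and we avoid the cutoff by proving regularity of minimizers. A comparison argument, related to Widman's hole filling \cite{Wi}, shows that $\alpha$ is of order $h$ on average over every ball of radius $1/h$. Like \cite{FHO}, we then work with the Bogoliubov--de Gennes equation. A parametrix in the magnetic Weyl calculus \cite{MP} turns it into a magnetic Poisson equation, to which elliptic estimates apply.

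Section~\ref{S6} completes the proofs of Theorems~\ref{T1} and~\ref{T2}. Theorem~\ref{T3} follows in Section~\ref{S7}, because the field energy controls exactly the norm of $\B$ that Theorem~\ref{T1} requires.

Constants $c,C,\nu>0$ may change from line to line. Unless stated otherwise, they depend only on $V$, $\mu$ and the constants in the hypotheses, and $T=\Tc(1-\tau)$ lies in $[\Tc/2,2\Tc]$.

\section{Preliminaries}\label{S2}

\subsection{Gibbs states and minimizers}

The symbol $\|\cdot\|$ denotes the norm of $L^2(\R^3)$ or the operator norm. A \emph{gap function} is a kernel $\Delta\in\cS^2$ that defines a bounded operator. For example, $Va$ is a gap function for every $a\in\cS^2$, because the Hilbert--Schmidt norms of the blocks $1_Q(Va)1_{Q+\lambda}$ are summable by Cauchy--Schwarz. We put
\[
H_\Delta=H_0+\delta=\begin{pmatrix}\hh&0\\0&-\overline\hh\end{pmatrix}+\begin{pmatrix}0&\Delta\\\overline\Delta&0\end{pmatrix},
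\qquad\Gamma_\Delta=\frac1{1+\e^{H_\Delta/T}},\qquad\alpha_\Delta=[\Gamma_\Delta]_{12}.
\]
We use two known facts, valid for all $T>0$. Their proofs do not depend on the particular form of the fields or of $\Delta$. The first is the Gibbs principle \cite[Sections~4.2, 4.3 and Lemma~6.1]{DHM1}: the state $\Gamma_\Delta$ is admissible, and it is the unique minimizer in
\begin{equation}\label{gibbs}
\Omega(\Delta)=\min_\Gamma\bigl\{\cF_T^0(\Gamma)-\cF^0_T(\Gamma_0)+\Re\langle\Delta,\alpha\rangle\bigr\}.
\end{equation}
The second is the following bound for admissible states, in which $V_y=V(\cdot-y)$; see \cite[Eqs.~(5.3)--(5.12)]{FHSS1} and \cite[Lemma~5.3]{DHM1}:
\begin{equation}\label{ent}
\cF_T(\Gamma)-\cF_T(\Gamma_0)\ge\fint_Q\bigl\langle\alpha(\cdot,y),(K_T(\hh)-V_y)\alpha(\cdot,y)\bigr\rangle\dd y+\frac{4T}5\Tr[(\alpha\alpha^*)^2].
\end{equation}

\begin{lem}\label{exist}
For $T>0$ the functional $\cF_T$ has a minimizer, and every minimizer satisfies $\Gamma=\Gamma_{-2V\alpha}$.
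\end{lem}

\begin{proof}
By coercivity \cite[Section~1.3]{DHM1}, $\Tr[(1+\pi^2)\gamma]$ is bounded along a minimizing sequence. Since $\gamma^2+\alpha\alpha^*\le\gamma$, the operators $\gamma$, $\alpha$ and $\pi\alpha$ are bounded in the local Hilbert--Schmidt norm, and we pass to weak limits. The interaction converges by Rellich's theorem and the decay of $V$. The difference $\cF_T^0(\Gamma)-\cF_T^0(\Gamma_0)$ is a multiple of the relative entropy. Written in eigenbases of the Bloch fibers of $\Gamma_0$, it is an integral of a sum of nonnegative terms that are continuous in the fibers of $\Gamma$. It is therefore lower semicontinuous by Fatou's lemma, and weakly so by convexity. The same holds for $\Tr[(1+\pi^2)\gamma]$, and hence the limit is a minimizer.

Now compare a minimizer $\Gamma$ with $(1-s)\Gamma+s\Gamma'$, use the convexity of $\cF^0_T$, and let $s\downarrow0$. This shows that $\Gamma$ minimizes \eqref{gibbs} with $\Delta=-2V\alpha$.
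\end{proof}

\subsection{Magnetic phases}

Let $\Phi(x,y,z)=\phi(x,y)+\phi(y,z)+\phi(z,x)$ be the flux through a triangle. We have $\pi\,\e^{\ii\phi(\cdot,y)}=\e^{\ii\phi(\cdot,y)}(p+A_y)$ with
\[
A_y(y+v)=\int_0^1t\,\B(y+tv)\wedge v\dd t .
\]
Minkowski's inequality gives
\begin{gather}
[\Phi(\cdot,\cdot+u,\cdot+v)]_2\le|u||v|\,[\B]_2,\qquad
[\,y\mapsto A_y(y+v)]_2\le|v|\,[\B]_2,\label{flux}\\
\int_{|x-y|\le\ell}|A_y|^2\le4\ell^2\int_{|x-y|\le\ell}|\B|^2.\label{radial}
\end{gather}
We write kernels as $a(x,y)=\e^{\ii\phi(x,X)+\ii\phi(y,X)}a(X,r)$ and regard $a(X)=a(X,\cdot)$ as a gauge-periodic function with values in $L^2(\R^3)$. On such functions
\[
(\e^{\ii Z\cdot\Pi}a)(X)=\e^{2\ii\phi(X,X+Z)}a(X+Z).
\]
For operators $\kk(Z)$ acting on the variable $r$ we put $\Op(\kk)=\int\kk(Z)\e^{\ii Z\cdot\Pi}\dd Z$. Finally, $\yy_s(Z)=\e^{-s|Z|}/(4\pi|Z|)$. By the diamagnetic inequality, $\yy_s(x-y)$ dominates the kernels of $(\pi^2+s^2)^{-1}$ and $(\Pi^2+s^2)^{-1}$.

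\subsection{Envelopes}

A positive periodic function $m$ is \emph{temperate} if $m(x)\le C(1+|x-y|)^\nu m(y)$. It is \emph{slow} if $m(x)\le C(1+h|x-y|)^\nu m(y)$. Both classes are closed under products. We use the notation
\begin{align*}
a\prec m\quad&\text{if}\quad|a(x,y)|\le Cm(X)\e^{-c|r|},\\
f=\cO(h^2m)\quad&\text{if}\quad[f/m]_2\le Ch^2 .
\end{align*}
In the first line $m(X)$ may be replaced by $m(x)$ if $m$ is temperate. In the second line a kernel $f$ is measured by $\|f(X)\|$. We have
\begin{align}
[f(\cdot+Z)/m]_q&\le C(1+|Z|)^\nu[f/m]_q&&\text{for temperate }m,\label{shift}\\
\|fm\|_1&\le C[f]_1\|m\|_1&&\text{for slow }m.\label{slow}
\end{align}
The second bound follows by averaging over balls of radius $1/h$. By the first, $\Op(\kk)$ preserves the class $\cO(h^2m)$ if $\int\e^{c|Z|}\|\kk(Z)\|\dd Z\le C$. To a periodic function $f\not\equiv0$ we associate the slow function
\[
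f^\sharp=\bigl(h^3(1+h|\cdot|)^{-4}*|f|^2\bigr)^{1/2}.
\]
It obeys $f^\sharp(x)\le(1+h|x-y|)^2f^\sharp(y)$ and
\begin{equation}\label{sharp}
f^\sharp\le C[f]_2,\qquad[f/f^\sharp]_2\le C,\qquad\|f^\sharp\|_q\le C\|f\|_q\quad(q\ge2).
\end{equation}

\begin{lem}\label{ell}
Let the fields be $h$-weak and let $m$ be slow. Let $u\in H^2_{\rm loc}$ be gauge-periodic with values in a Hilbert space, and assume $\|u(X)\|\le Cm(X)$ and $\Pi^2u=\cO(h^2m)$. Then
\[
\Pi_j\Pi_ku=\cO(h^2m),\qquad[m^{-1}(1-\cos(Z\cdot\Pi))u]_2\le Ch^2(1+|Z|)^\nu .
\]
If $u$ is scalar, then also $[m^{-1}\Pi u]_4\le Ch$ and $[m^{-1}\sin(Z\cdot\Pi)u]_4\le Ch(1+|Z|)^\nu$.
\end{lem}

\begin{proof}
We rescale to $h=1$ and first let $u$ be scalar. On a ball $\mathcal B_2$ of radius $2$ we choose the divergence-free gauge with vanishing normal component. Then $\|A\|_{H^1(\mathcal B_2)}\le C$, and hence $A$ is bounded in $L^6$. The following bounds hold on successively smaller balls, in terms of $\|u\|_{L^2(\mathcal B_2)}+\|\Pi^2u\|_{L^2(\mathcal B_2)}$. Integration by parts gives $\Pi u\in L^2$. The diamagnetic inequality gives $u\in L^6$, and so $\nabla u\in L^2$. From
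\[
p^2u=\Pi^2u-4A\cdot pu-4A^2u
\]
we obtain $u\in W^{2,3/2}$, hence $\nabla u\in L^3$, and then $u\in H^2\subset L^\infty\cap W^{1,6}$. Consequently $\Pi_j\Pi_ku\in L^2$ and $\Pi u\in L^4$ on the unit ball. The $L^2$-bound extends to vector-valued $u$ by summing over components. The remaining claims follow from \eqref{shift} and the identities $1-\cos x=x^2\int_0^1(1-t)\cos(tx)\dd t$ and $\sin x=x\int_0^1\cos(tx)\dd t$.
\end{proof}

\section{Trial States and their BCS Energy}\label{S3}

\subsection{The Gibbs states \texorpdfstring{$\Gamma_\Delta$}{}}

Let $R_\Delta=(\ii\omega-H_\Delta)^{-1}$. The partial fraction expansion of $\tanh$ and the resolvent equation give
\begin{equation}\label{expand}
\alpha_\Delta=T\sum_\omega[R_\Delta]_{12}=-\tfrac12L_T\Delta+\cN(\Delta),
\end{equation}
where
\[
L_T\Delta=-2T\sum_\omega[R_0\delta R_0]_{12},\qquad
\cN(\Delta)=T\sum_\omega[R_0\delta R_0\delta R_\Delta\delta R_0]_{12}.
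\]
The cubic part of $\cN$ is $\frac12N_T$ with $N_T(\Delta)=2T\sum_\omega[R_0(\delta R_0)^3]_{12}$. The next lemma says that these maps are almost local. It requires no smallness of the fields.

\begin{lem}\label{local}
Let $m,\zeta\le C$ be temperate and let $\Delta,\Delta'\prec m$. Then
\[
L_T\Delta\prec m,\qquad\cN(\Delta)\prec m^3,\qquad\cN(\Delta)-\tfrac12N_T(\Delta)\prec m^5 .
\]
If $\Delta-\Delta'\prec m\zeta$, then $L_T(\Delta-\Delta')\prec m\zeta$ and $\cN(\Delta)-\cN(\Delta')\prec m^3\zeta$.
\end{lem}

\subsection{The BCS energy of the states \texorpdfstring{$\Gamma_\Delta$}{}}

By \eqref{gibbs}, the difference $\Omega(\Delta')-\Omega(\Delta)$ lies between $\Re\langle\Delta'-\Delta,\alpha_{\Delta'}\rangle$ and $\Re\langle\Delta'-\Delta,\alpha_\Delta\rangle$. The resolvent equation shows that $\Delta\mapsto\alpha_\Delta$ is Lipschitz continuous in $\cS^2$. Hence
\begin{equation}\label{Omega}
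\Omega(\Delta)=\int_0^1\Re\langle\Delta,\alpha_{t\Delta}\rangle\dd t .
\end{equation}
Let $\cJ(\Delta)=\cF_T(\Gamma_\Delta)-\cF_T(\Gamma_0)=\Omega(\Delta)-\Re\langle\Delta,\alpha_\Delta\rangle-\langle\alpha_\Delta,V\alpha_\Delta\rangle$. Inserting \eqref{expand}, we find
\begin{equation}\label{J}
\cJ(\Delta)=\tfrac14\cQ_T(\Delta)+\fint_Qj_\Delta(X)\dd X
\end{equation}
with the density
\[
j_\Delta=\Re\int\dd r\,\Bigl\{\overline\Delta\Bigl(\int_0^1\cN(t\Delta)\dd t-\cN(\Delta)\Bigr)+V\,\overline{L_T\Delta}\,\cN(\Delta)-V|\cN(\Delta)|^2\Bigr\}.
\]
In the situation of Lemma~\ref{local},
\begin{equation}\label{j}
|j_\Delta|\le Cm^4,\qquad|j_\Delta-j_{\Delta'}|\le Cm^4\zeta .
\end{equation}
For $a\in\cS^2$ put $\cG(a)=\Omega(-2Va)+\langle a,Va\rangle$. Completing a square in \eqref{gibbs}, as in the representation formula of \cite[Section~3.2]{DHM1}, we obtain for all admissible $\Gamma$
\begin{equation}\label{rep}
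\cF_T(\Gamma)-\cF_T(\Gamma_0)\ge\cG(a)-\langle\alpha-a,V(\alpha-a)\rangle,
\end{equation}
with equality if $\Gamma=\Gamma_{-2Va}$.

Let $\Psi\in H^2_{\rm loc}$ be gauge-periodic. We call $(\Psi,m)$ a \emph{regular pair} if
\[
m\text{ is slow},\qquad m\le Ch,\qquad|\Psi|\le Cm,\qquad\Pi^2\Psi=\cO(h^2m).
\]
We write $a_\Psi(X,r)=\alpha_*(r)\Psi(X)$ and $\Delta_\Psi=-2Va_\Psi$.

\begin{prop}\label{trial}
Let the fields be $h$-weak and let $(\Psi,m)$ be a regular pair. For all $T\in[\Tc/2,2\Tc]$,
\begin{equation}\label{tr1}
\|L_TVa_\Psi-\Psi\,K_T^{-1}t_*\|_2\le Ch^2\|m\|_2 .
\end{equation}
If $|\tau|\le h^2$, then
\begin{align}
\|\alpha_{\Delta_\Psi}-a_\Psi\|_2&\le Ch^2\|m\|_2,\label{tr2}\\
\bigl|\tfrac18\langle\Delta_\Psi,N_T(\Delta_\Psi)\rangle-\Lambda_3\|\Psi\|_4^4\bigr|&\le Ch^2\|m\|_4^4,\label{tr3}\\
|\cG(a_\Psi)-\cE_\tau(\Psi)|&\le Ch^4\|m\|_2^2 .\label{tr4}
\end{align}
\end{prop}

\subsection{The upper bound in Theorem \ref{T1}}\label{upper}

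Let $\Psi\ne0$ minimize $\cE_{\tau'}$, where $|\tau'|\le2h^2$. It solves
\[
\Lambda_0\Pi^2\Psi=(\Lambda_2\tau'-\Lambda_1W-2\Lambda_3|\Psi|^2)\Psi .
\]
Kato's inequality and the maximum principle give $|\Psi|\le Ch$, and hence $|\Pi^2\Psi|\le Ch^2|\Psi|$. It follows that $|\Psi|\le Ch^2\,\yy_h*|\Psi|\le C\Psi^\sharp$, the last step by Cauchy--Schwarz. Thus $(\Psi,\Psi^\sharp)$ is a regular pair. The case of equality in \eqref{rep}, together with \eqref{tr2}, \eqref{tr4} and \eqref{sharp}, yields
\[
\FB(T)\le\cE_\tau(\Psi)+C_1\Lambda_2h^4\|\Psi\|_2^2=\cE_{\tau-C_1h^4}(\Psi)
\]
with $C_1$ independent of $\tau'$. The choice $\tau'=\tau-C_1h^4$ proves the upper bound in \eqref{main}. If $\Psi=0$ is a minimizer, that bound is trivial. The estimate $|\Psi|\le Ch$ also shows that $|\EGL(\tau\pm Ch^4)-\EGL(\tau)|\le C'h^6$.

\section{Proofs of the Results in Section \ref{S3}}\label{S4}

\subsection{Magnetic resolvent estimates}\label{S41}

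Put $\bb=[\B]_2+\|W\|_\infty$. In this subsection $\bb$ need not be small, and all statements remain true if $[\cdot]_q$ is replaced by $\|\cdot\|_q$ throughout.

Let $f$ be a periodic function that depends on the fields. We say that it has an \emph{expansion of size $M$} if $f=f_0+f_1+f_2$, where the constant $f_0$ is its value for vanishing fields, $f_1$ is linear in $(\B,W)$, and
\[
|f|,|f_0|\le M,\qquad[f_1]_2\le M\bb,\qquad[f_2]_1\le M\bb^2 .
\]
Since $|f-f_0|\le|f_1|+\min\{2M,|f_2|\}$, this implies
\begin{equation}\label{first}
[f-f_0]_2\le CM\bb .
\end{equation}
A product of two such functions has an expansion of size $CMM'$, with linear term $f_0f_1'+f_1f_0'$ and remainder $(f-f_0)(f'-f_0')+f_0f_2'+f_2f_0'$. By \eqref{flux}, the function $\e^{\ii\Phi(\cdot,\cdot+u,\cdot+v)}$ has an expansion of size $(1+|u||v|)^2$.

We consider spectral parameters with $\dist(z,[-\mu-\frac12,\infty))\ge c_0(1+|z|)$ for a fixed small $c_0>0$, and we write
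\[
k=(1+|z|)^{1/2},\qquad Y_z(v)=\frac{\e^{-ck|v|}}{|v|},\qquad
g^z(v)=-\frac{\e^{-\sqrt{-z-\mu}\,|v|}}{4\pi|v|}.
\]
The kernel of $G^z=(z-\hh)^{-1}$ is written as $G^z(x,y)=\e^{\ii\phi(x,y)}\hat G^z(x,y)$.

\begin{lem}\label{res}
The function $X\mapsto\hat G^z(X+u,X+v)$ has an expansion of size $CY_z(u-v)$. The constant term of $\hat G^z(x,y)$ is $g^z(x-y)$, and the linear term is
\[
g_1^z(x,y)=\int\bigl(\ii\nabla g^z(w-x)\cdot A_y(w)+W(w)g^z(w-x)\bigr)g^z(w-y)\dd w .
\]
\end{lem}

\begin{proof}
\emph{Step 1.} We use the method of Combes and Thomas \cite{CT}. With $\Theta=\pi^2+k^2$, the spectral theorem gives $\|\Theta^{1/2}G^z\Theta^{1/2}\|\le C$. If $f$ is real and $|\nabla f|\le ck$, the form $\e^f\hh\e^{-f}-\hh$ is bounded by $Cc\,\Theta$. For small $c$ a Neumann series yields
\begin{equation}\label{CT}
k^2\|\e^fG^z\e^{-f}\|+k\|\e^f\pi G^z\e^{-f}\|+k\|\e^fG^z\pi\e^{-f}\|+\|\e^f\pi G^z\pi\e^{-f}\|\le C .
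\end{equation}
Unbounded $f$ are included by truncation. With $\vartheta=z+\mu-W+k^2=O(k^2)$ we have
\[
G^z=-\Theta^{-1}-\Theta^{-1}\vartheta\Theta^{-1}+\Theta^{-1}\vartheta G^z\vartheta\Theta^{-1}.
\]
Since $\|\e^{ck|\cdot|}\yy_k\|^2\le C/k$, the kernels of the last two terms are bounded by $Ck\e^{-ck|x-y|}$. Hence $|G^z(x,y)|\le CY_z(x-y)$.

\emph{Step 2.} Let $\tilde G^z$ and $S^z$ be the operators with the kernels
\[
\tilde G^z_y(x)=\e^{\ii\phi(x,y)}g^z(x-y),\qquad S^z_y(x)=A_y(x)\tilde G^z_y(x).
\]
Because $A_y(x)\cdot\nabla g^z(x-y)=0$, we have $(z-\hh)\tilde G^z=1-E^z$ in the sense of forms, where $E^z=\pi\cdot S^z+W\tilde G^z$. Thus $G^z=\tilde G^z+G^zE^z$. We insert the adjoint of this identity for $\bar z$ and obtain $G^z=\tilde G^z+\tilde G^zE^z+(E^{\bar z})^*G^zE^z$. In terms of kernels,
\begin{equation}\label{exact}
G^z(x,y)=\e^{\ii\phi(x,y)}\bigl(g^z(x-y)+\tilde g_1^z(x,y)\bigr)+\langle S_x^{\bar z},S_y^z\rangle+\langle E_x^{\bar z},G^zE_y^z\rangle .
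\end{equation}
Here $\tilde g_1^z$ is defined like $g_1^z$, with an additional factor $\e^{\ii\Phi(x,w,y)}$ in the integrand.

From \eqref{flux} and $|\nabla g^z(v)|\le C|v|^{-2}\e^{-ck|v|}$ we get
\[
[g_1^z(\cdot+v,\cdot)]_2\le C\bb k^{-1}\e^{-ck|v|},\qquad
[(\tilde g_1^z-g_1^z)(\cdot+v,\cdot)]_1\le C\bb^2k^{-3}\e^{-ck|v|}.
\]
Put $b(y)=k^{3/2}\|\e^{ck|\cdot-y|}S_y^z\|+\|W\|_\infty$. Then $[b]_2\le C\bb$, by \eqref{flux} and $\int\e^{2ck|v|}|v|^2|g^z|^2\le Ck^{-3}$. By \eqref{CT}, the last two terms in \eqref{exact} are bounded by $Ck^{-3}b(x)b(y)\e^{-ck|x-y|}$. Since $[b(\cdot+v)b]_1\le[b]_2^2$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{local}}\label{S42}

Let $\|\Delta\|\le C$ and $\Theta=1+|H_0|$. Then $\|\Theta^{1/2}R_\Delta\Theta^{1/2}\|\le C$, and the norms of $\Theta^{1/2}R_\Delta$ and $R_\Delta\Theta^{1/2}$ are at most $C|\omega|^{-1/2}$. The Neumann series therefore provides $\varepsilon_0>0$ such that
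\begin{equation}\label{CT2}
\|\e^fR_\Delta\e^{-f}\|\le C|\omega|^{-1}\qquad\text{if}\quad|\nabla f|\le\varepsilon_0\quad\text{and}\quad\|\e^f\Delta\e^{-f}-\Delta\|\le\varepsilon_0 .
\end{equation}
Assume now that
\begin{equation}\label{L2dec}
\sup_x\|\e^{c|x-\cdot|}\Delta(x,\cdot)\|\le C,
\end{equation}
which holds if $\Delta\prec1$. By Schur's test, \eqref{CT2} applies to $f=c'|\cdot-y|$ with small $c'$. Lemma~\ref{res} gives $\|\e^f\delta R_0(\cdot,y)\|\le C|\omega|^{-1}$ and $\|\e^fR_0\e^{-f}\|_{L^2\to L^\infty}\le C|\omega|^{-1/4}$. Since $R_\Delta-R_0=R_0(1+\delta R_\Delta)\delta R_0$, we conclude that
\begin{equation}\label{Rker}
|(R_\Delta-R_0)(x,y)|\le C|\omega|^{-5/4}\e^{-c|x-y|}.
\end{equation}
Hence $|R_\Delta(x,y)|\le Y'_\omega(x-y)$ for a function with $\int\e^{c|v|}Y'_\omega(v)\dd v\le C|\omega|^{-1}$.

Consider a product of $j+1\ge2$ such resolvents, alternating with $j$ kernels that are $\prec m_1,\dots,\prec m_j$ for temperate $m_i$. We move all factors $m_i$ to the point $x$, which costs polynomial weights. The product is then bounded by $C|\omega|^{-j-1}(m_1\cdots m_j)(x)\e^{-c|x-y|}$, and this is summable in $\omega$. All claims of the lemma are of this form. For the third we use that $R_0(\delta R_0)^4$ is diagonal, and for the last we use $R_\Delta-R_{\Delta'}=R_\Delta(\delta-\delta')R_{\Delta'}$. \qed

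\subsection{A representation formula for \texorpdfstring{$L_T$}{LT}}

From now on in this section the fields are $h$-weak. We have
\[
(L_Ta)(x,y)=2T\sum_\omega\iint G^{\ii\omega}(x,x')G^{-\ii\omega}(y,y')a(x',y')\dd x'\dd y' .
\]
With $x'=X+Z+\frac s2$ and $y'=X+Z-\frac s2$ this becomes
\begin{equation}\label{Lrep}
\begin{split}
(L_Ta)(X,r)&=\iint l(X;Z,r,s)\,(\e^{\ii Z\cdot\Pi}a)(X,s)\dd Z\dd s,\\
l&=2T\e^{\ii\Phi'}\sum_\omega\hat G^{\ii\omega}(x,x')\hat G^{-\ii\omega}(y,y').
\end{split}
\end{equation}
Here $\Phi'$ is the sum of the fluxes through the polygons $(X,x,x',X+Z)$ and $(X,y,y',X+Z)$. By Lemma~\ref{res}, $l(\,\cdot\,;Z,r,s)$ has an expansion of size
\[
C(1+|Z|+|r|+|s|)^\nu\,\mathcal Y(Z,r-s),\qquad
\mathcal Y(Z,r)=\sum_\omega Y_{\ii\omega}(Z-\tfrac r2)Y_{\ii\omega}(Z+\tfrac r2),
\]
and $\iint\e^{c|Z|+c|r|}\mathcal Y\le C\sum_\omega\omega^{-2}\le C$. The constant term is $k_T(Z,r-s)$, where
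\[
k_T(Z,r)=2T\sum_\omega g^{\ii\omega}(Z-\tfrac r2)g^{-\ii\omega}(Z+\tfrac r2).
\]
Let $\kk_T(Z)$ denote convolution with $k_T(Z,\cdot)$. It is even in $Z$, and
\begin{equation}\label{symbol}
\hat\kk_T(q):=\int\kk_T(Z)\e^{\ii Z\cdot q}\dd Z=\Xi_T\bigl((p+\tfrac q2)^2-\mu,(p-\tfrac q2)^2-\mu\bigr),\qquad\hat\kk_T(0)=K_T^{-1}.
\end{equation}

\begin{lem}\label{Lapprox}
If $m$ is temperate and $a\prec m$, then $L_Ta=\Op(\kk_T)a+\cO(h^2m)$. If $|\tau|\le h^2$, then $\kk_T$ may be replaced by $\kk_{\Tc}$.
\end{lem}

\begin{proof}
For fixed $r$, \eqref{first} and Minkowski's inequality give
\[
[m^{-1}(L_Ta-\Op(\kk_T)a)(\cdot,r)]_2\le Ch^2\e^{-c|r|}.
\]
We square this and integrate over $r$. The second claim follows from $\iint\e^{c|Z|}|\partial_Tk_T|\le C$, a consequence of $\partial_zg^z=-g^z*g^z$.
\end{proof}

\subsection{Proof of Proposition \ref{trial}}

Since $\kk_T$ is even, $\Op(\kk_T)=K_T^{-1}+\int\kk_T(Z)(\cos(Z\cdot\Pi)-1)\dd Z$. Hence \eqref{tr1} follows from Lemmas~\ref{Lapprox} and~\ref{ell} and from \eqref{slow}. Together with \eqref{expand}, Lemma~\ref{local} and $\|K_T^{-1}t_*-\alpha_*\|\le C|\tau|$, it implies \eqref{tr2}.

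We abbreviate $\Psi_Z=\e^{\ii Z\cdot\Pi}\Psi=\cos(Z\cdot\Pi)\Psi+\ii\sin(Z\cdot\Pi)\Psi$ and use the following observation twice. Take a product of $j$ factors $\Psi_{Z_i}$ or $\overline{\Psi_{Z_i}}$, and average it over $\mathbf Z\mapsto-\mathbf Z$, where $\mathbf Z=(Z_1,\dots,Z_j)$. The terms with an odd number of sines drop out. By Lemma~\ref{ell}, the result equals the product at $\mathbf Z=0$ up to an error
\begin{equation}\label{parity}
(1+|\mathbf Z|)^\nu\,\cO(h^2m^j).
\end{equation}

\paragraph{The quartic term.}
We write out the four kernels $\Delta_\Psi$, with centers $X$ and $X+Z_i$, and integrate over their relative coordinates. This gives
\[
\langle\Delta_\Psi,N_T(\Delta_\Psi)\rangle=\fint_Q\dd X\int_{\R^9}\dd\mathbf Z\;\mathfrak n(X,\mathbf Z)\,\overline\Psi\,\Psi_{Z_1}\overline{\Psi_{Z_2}}\Psi_{Z_3}.
\]
The function $\mathfrak n$ is a sum over $\omega$ of integrals of four factors $t_*$, four factors $\hat G^{\pm\ii\omega}$, and a phase. By gauge invariance the line integrals in this phase form closed polygons, so it is a sum of fluxes through triangles. Hence $\mathfrak n(\cdot,\mathbf Z)$ has an expansion whose size has bounded moments of all orders in $\mathbf Z$. By \eqref{first} and \eqref{slow}, replacing $\mathfrak n$ by its constant term $\mathfrak n_0(\mathbf Z)$ costs $Ch^2\|m\|_4^4$. Since $\mathfrak n_0$ is even, \eqref{parity} allows us to replace the product by $|\Psi|^4$ at the same cost. Finally, $\int\mathfrak n_0$ is the value of the left side for $\Psi=1$ and vanishing fields. In Fourier space one reads off that it equals $8\Lambda_3+O(|\tau|)$. This proves \eqref{tr3}.

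\paragraph{The quadratic term.}
By \eqref{Omega}, Lemma~\ref{local}, \eqref{tr3} and $m\le Ch$,
\begin{equation}\label{G1}
\cG(a_\Psi)=\langle\alpha_*,V\alpha_*\rangle\|\Psi\|_2^2-\fint_Q\dd X\int\dd Z\;\mathfrak l(X,Z)\,\overline\Psi\Psi_Z+\Lambda_3\|\Psi\|_4^4+O(h^4\|m\|_2^2),
\end{equation}
where $\mathfrak l=\iint t_*(r)\,l\,t_*(s)\dd r\dd s$. The function $\mathfrak l$ has an expansion $\mathfrak l_0+\mathfrak l_1+\mathfrak l_2$ whose size has bounded moments in $Z$. By \eqref{slow}, the term $\mathfrak l_2$ contributes $O(h^4\|m\|_2^2)$.

The function $\mathfrak l_0(Z)$ is radial, and its Fourier transform is $I(T,\mu,q)$. We use $|\cos x-1+\frac12x^2|\le x^4$ and $\|(Z\cdot\Pi)^2\Psi\|_2\le C|Z|^2h^2\|m\|_2$ to obtain
\[
\int\mathfrak l_0(Z)\langle\Psi,\Psi_Z\rangle\dd Z=I(T,\mu,0)\|\Psi\|_2^2+\tfrac16\nabla_q^2I(T,\mu,0)\|\Pi\Psi\|_2^2+O(h^4\|m\|_2^2).
\]
Since $\|\Pi\Psi\|_2\le Ch\|m\|_2$, an expansion around $\Tc$ turns the right side into
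\begin{equation}\label{G2}
(\langle\alpha_*,V\alpha_*\rangle+\Lambda_2\tau)\|\Psi\|_2^2-\Lambda_0\|\Pi\Psi\|_2^2+O(h^4\|m\|_2^2).
\end{equation}

The term $\mathfrak l_1$ is built from $g_1^z$ and from fluxes. Both are integrals of translates of $\mathsf F=(\B,W)$. Its contribution to the double integral in \eqref{G1} therefore has the form
\[
\fint_Q\dd X\int\eta(\mathrm dZ,\mathrm dZ')\cdot\mathsf F(X+Z')\,\overline{\Psi(X)}\Psi_Z(X)
\]
with a $\mathbb C^4$-valued measure $\eta$ that does not depend on the fields and has bounded moments. The measure is even, since $g^z$, $t_*$, $\nabla g^z(u)\cdot(\B\wedge v)$ and $\B\cdot(u\wedge v)$ are unchanged when all displacement vectors are reflected. We shift $X$ by $-Z'$ and obtain
\[
\fint_Q\dd X\int\eta(\mathrm dZ,\mathrm dZ')\cdot\mathsf F(X)\,\e^{2\ii\Phi(X,X-Z',X+Z-Z')}\,\overline{\Psi_{-Z'}(X)}\Psi_{Z-Z'}(X).
\]
By \eqref{flux} and \eqref{slow}, dropping the phase costs $Ch^4\|m\|_2^2$. By \eqref{parity}, replacing the last two factors by $|\Psi|^2$ costs the same. We are left with $\fint_Q\eta(\R^6)\cdot\mathsf F\,|\Psi|^2$. The coefficient of $\B$ is a rotation-invariant vector and thus vanishes. For constant $W$ and $\B=0$ we have $g_1^z=-W\partial_\mu g^z$. Hence the coefficient of $W$ is $-\partial_\mu I(T,\mu,0)=-\Lambda_1+O(h^2)$. Together with \eqref{G1} and \eqref{G2}, this proves \eqref{tr4}. \qed

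\section{The Structure of Minimizers}\label{S5}

This section is concerned with the following result.

\begin{thm}\label{struct}
In the situation of Theorem~\ref{T1}, let $\Gamma$ be a minimizer with $\alpha\neq0$. Then there is a regular pair $(\Psi,m)$ such that
\[
\alpha\prec m,\qquad\alpha-a_\Psi=\cO(h^2m),\qquad\|m\|_q\le C\|\Psi\|_q\quad(q=2,4).
\]
\end{thm}

Throughout the section $\Gamma$ is a minimizer with $\alpha\ne0$, and $\Delta=-2V\alpha$. Let $1_u$ be the indicator function of the unit cube centered at $u$, and put
\[
\varrho(u)=\|1_u\alpha\|\le1,\qquad n=(1+|\cdot|)^{-8}*\varrho .
\]
The function $n$ is positive, continuous, bounded and temperate.

\subsection{A pointwise bound}

\begin{lem}\label{point}
For arbitrary fields, $\alpha\prec n$.
\end{lem}

\begin{proof}
By Lemma~\ref{exist} and \eqref{expand},
\begin{equation}\label{bdg}
\alpha=T\sum_\omega G^{\ii\omega}\Delta[R_\Delta]_{22}=T\sum_\omega[R_\Delta]_{11}\Delta(\ii\omega+\overline\hh)^{-1}.
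\end{equation}

\emph{Step 1: Boundedness.} Since $\|(1+\pi^2)^{9/10}G^{\ii\omega}\|\le C|\omega|^{-1/10}$, we have $\|(1+\pi^2)^{9/10}\alpha\|\le C\|\Delta\|$. We interpolate with $\|\alpha\|\le1$. The diamagnetic inequality then gives
\[
\sup_x\|\alpha(x,\cdot)\|=\|\alpha\|_{L^2\to L^\infty}\le C\|(1+\pi^2)^{4/5}\alpha\|\le C\|\Delta\|^{8/9}.
\]
By Schur's test, $\|\Delta\|\le2\|V\|_{L^2}\sup_x\|\alpha(x,\cdot)\|$. Since $\|\Delta\|$ is finite, both quantities are bounded by $C$.

\emph{Step 2: Decay.} For $\ell>0$ let $M(a)=\sup_x\|\e^{a\min\{|x-\cdot|,\ell\}}\alpha(x,\cdot)\|$, which is continuous in $a\ge0$. For $f=-a\min\{|\cdot-x_0|,\ell\}$, Schur's test gives
\[
\|\e^f\Delta\e^{-f}-\Delta\|\le v(a)M(a),\qquad v(a)=2\|(1-\e^{-a|\cdot|})V\|_{L^2}.
\]
If $a\le\varepsilon_0$ and $v(a)M(a)\le\varepsilon_0$, then \eqref{CT2} and \eqref{bdg} imply
\[
M(a)\le C\sup_{x_0}\|\e^f\alpha\e^{-f}\|_{L^2\to L^\infty}\le C\sum_\omega|\omega|^{-5/4}\le C_1,
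\]
with $C_1$ independent of $\ell$. Choose $0<a_0\le\varepsilon_0$ with $2C_1v(a_0)\le\varepsilon_0$. On $[0,a_0]$ the bound $M\le2C_1$ implies $M\le C_1$, and so $M(a_0)\le C_1$ by continuity. Letting $\ell\to\infty$ we obtain \eqref{L2dec}. Now \eqref{Rker} shows that $\alpha\prec1$.

\emph{Step 3: Comparison with $n$.} Let $\|a\|_*=\sup_{x,y}\e^{c_1|x-y|}|a(x,y)|/n(x)$. For small $c_1$, Step~2 shows that $\|\Delta\|_*<\infty$. Multiplication from either side by a kernel bounded by $Y(x-y)$ increases $\|\cdot\|_*$ at most by the factor $\int\e^{c_1|v|}(1+|v|)^8Y(v)\dd v$. By Section~\ref{S42} and \eqref{bdg}, we thus have $\|\alpha\|_*\le C\|\Delta\|_*$.

For $P=\theta(\pi^2+\theta)^{-1}$ with $\theta\ge1$ this factor is at most $C$. For
\[
(1-P)G^{\ii\omega}=(\pi^2+\theta)^{-1}\bigl((\ii\omega+\mu-W)G^{\ii\omega}-1\bigr)
\]
it is at most $C\min\{|\omega|^{-1},\theta^{-1}\}\le C|\omega\theta|^{-1/2}$. The two formulas in \eqref{bdg} therefore give $\|\alpha-P\alpha\overline P\|_*\le C\theta^{-1/2}\|\Delta\|_*$. Inserting $\int1_u\dd u=1$, we also find
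\[
|(P\alpha\overline P)(x,y)|\le\int\|1_uP(x,\cdot)\|\,\varrho(u)\,\|P(\cdot,y)\|\dd u\le C_\theta\,n(x).
\]
We use this for $|x-y|\le\ell$. For $|x-y|>\ell$ we use $|V|\le C\ell^{-2}$. The result is
\[
\|\Delta\|_*\le C(\theta^{-1/2}+\ell^{-2})\|\Delta\|_*+C_{\theta,\ell}.
\]
Large $\theta$ and $\ell$ give $\|\Delta\|_*\le C$, and hence $\|\alpha\|_*\le C$.
\end{proof}

\subsection{A lower bound for the BCS functional}

Let $\Gamma'$ be any admissible state and $\varrho'(u)=\|1_u\alpha'\|$. Then $\varrho'(u)^4$ is bounded by the ordinary trace of $1_u(\alpha'\alpha'^*)^21_u$, whose mean over $u$ is $\Tr[(\alpha'\alpha'^*)^2]$. With the function $U$ of Proposition~\ref{eig}, the bound \eqref{ent} implies
\begin{equation}\label{coerc}
\cF_T(\Gamma')-\cF_T(\Gamma_0)\ge c\|\varrho'\|_4^4-C\fint_Q(U(y)+|\tau|)\,\|\alpha'(\cdot,y)\|^2\dd y .
\end{equation}
For the minimizer we have $\|\alpha(\cdot,y)\|\le Cn(y)$ and $\|n\|_4\le C\|\varrho\|_4$. Therefore, for arbitrary fields,
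\begin{equation}\label{crude}
\FB(T)\ge-C\bigl(\|\B\|_2^2+\|W\|_\infty^2+\tau^2\bigr).
\end{equation}

\subsection{A bound on every macroscopic ball}

In the rest of this section the fields are $h$-weak, $|\tau|\le h^2$, and $h$ is small.

\begin{lem}\label{hole}
We have $[n]_4\le Ch$.
\end{lem}

\begin{proof}
Fix $x_0$ and put $w(x)=\sum_{\lambda\in\cL}(1+h|x-x_0-\lambda|)^{-4}$. Then $w(x)\le(1+h|x-y|)^4w(y)$. For $0<\varepsilon\le1$ and $t>0$ let
\[
I_t=\{w>t\},\qquad\Sigma_t=\{t\e^{-\varepsilon}\le w\le t\},\qquad\zeta_t=(1+\dist(\cdot,\Sigma_t))^{-6},
\]
with $\zeta_t=0$ if $\Sigma_t$ is empty. Let $\vartheta$ equal $\frac\pi2$ on $I_t$, $\frac\pi2(1+\varepsilon^{-1}\ln(w/t))$ on $\Sigma_t$, and $0$ elsewhere. Then $|\nabla\vartheta|\le Ch/\varepsilon$. We put $\Delta_1=\sin\vartheta(X)\,\Delta$ and $\Delta_2=\cos\vartheta(X)\,\Delta$.

\emph{Step 1.} Minimality gives $\cJ(\Delta_2)\ge\cJ(\Delta)$. We claim that
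\begin{equation}\label{ims}
\cJ(\Delta_1)\le\cJ(\Delta_1)+\cJ(\Delta_2)-\cJ(\Delta)\le C\fint_Q\zeta_t\,(n^4+h^2\varepsilon^{-2}n^2).
\end{equation}
We use \eqref{J}. In $\cQ_T(\Delta_1)+\cQ_T(\Delta_2)-\cQ_T(\Delta)$ the kernel of $L_T-L_TVL_T$ is multiplied by $\cos(\vartheta(X)-\vartheta(X'))-1$. This factor is bounded by $Ch^2\varepsilon^{-2}|X-X'|^2$, and it vanishes if $|X-X'|<\dist(X,\Sigma_t)$. The kernel is dominated by a convolution kernel on $\R^6$ with an exponential moment, and $\Delta\prec n$. This gives the second term in \eqref{ims}.

The kernels $\Delta-\Delta_1$ and $\Delta_2$ are $\prec n(1+\dist(\cdot,I_t^c))^{-6}$, and the last factor equals $\zeta_t$ on $I_t$. By \eqref{j}, we have $|j_{\Delta_1}+j_{\Delta_2}-j_\Delta|\le C\zeta_tn^4$ on $I_t$. Outside $I_t\cup\Sigma_t$ the same argument applies with $\Delta_1$ and $\Delta_2$ interchanged. On $\Sigma_t$ the bound follows from $\zeta_t=1$. This proves \eqref{ims}.

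\emph{Step 2.} We apply \eqref{coerc} to $\Gamma'=\Gamma_{\Delta_1}$. Lemma~\ref{local} shows that $|\varrho-\varrho'|\le C\zeta_tn$ on $I_t$, and that $\|\alpha'(\cdot,y)\|\le C(1_{I_t}+\zeta_t)(y)\,n(y)$ everywhere. With \eqref{ims} we obtain
\begin{equation}\label{level}
\fint_Q1_{I_t}\varrho^4\le C\fint_Q\Bigl(\zeta_tn^4+(U+h^2\varepsilon^{-2})(1_{I_t}+\zeta_t)n^2\Bigr).
\end{equation}

\emph{Step 3.} We integrate \eqref{level} over $t>0$. Clearly $\int1_{I_t}\dd t=w$. If $\dist(x,\Sigma_t)\le d$, then
\[
(1+hd)^{-4}w(x)\le t\le\e^\varepsilon(1+hd)^4w(x).
\]
This interval has length at most $C(\varepsilon+h)(1+d)^4w(x)$, and hence $\int\zeta_t\dd t\le C(\varepsilon+h)w$. Moreover, Jensen's inequality and $(1+|\cdot|)^{-8}*w\le Cw$ give $\fint wn^4\le C\fint w\varrho^4$. Thus
\[
\fint_Qwn^4\le C(\varepsilon+h)\fint_Qwn^4+C\fint_Qw\,(U+h^2\varepsilon^{-2})n^2 .
\]
We fix a small $\varepsilon$ and conclude that $\fint wn^4\le C\fint w\,(U^2+h^4)$. Unfolding the sum in $w$ and using $[U]_2\le Ch^2$, we arrive at $\int_{\R^3}(1+h|x-x_0|)^{-4}n(x)^4\dd x\le Ch$. Since $x_0$ is arbitrary, this is the claim.
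\end{proof}

\subsection{Reduction to a magnetic Poisson equation}

We abbreviate $\kk=\kk_{\Tc}$. The equation $\alpha=L_TV\alpha+\cN(\Delta)$ and Lemmas~\ref{local}, \ref{Lapprox}, \ref{point} and~\ref{hole} give
\begin{equation}\label{eq}
\alpha-\Op(\kk V)\alpha=\cO(h^2n).
\end{equation}

\begin{lem}\label{para}
There are operators $\mathsf p(Z)$ with $\int\e^{c|Z|}\|\mathsf p(Z)\|\dd Z\le C$ such that
\[
(1+\hat{\mathsf p}(q))(1-\hat\kk(q)V)=\frac{q^2}{1+q^2}=1-\hat\yy_1(q),\qquad q\in\R^3 .
\]
\end{lem}

\begin{proof}
With $t=\tanh\frac E{2T}$ and $t'=\tanh\frac{E'}{2T}$ we have
\[
\frac1{\Xi_T(E,E')}-\frac{K_T(E)+K_T(E')}2=\frac{(K_T(E)-K_T(E'))(t^2-t'^2)}{2(t+t')^2}\ge0,
\]
since $K_T$ and $t^2$ increase with $|E|$. (A comparison of this kind is also used in \cite{FHL}.) Let $P_\pm$ be the projections onto $\e^{\pm\ii q\cdot r/2}\alpha_*$. By \eqref{symbol} and the spectral gap of $K_{\Tc}-V$,
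\[
\hat\kk(q)^{-1}-V\ge c\,(2-P_+-P_-)\ge c\Bigl(1-\Bigl|\int\alpha_*^2\,\e^{\ii q\cdot r}\dd r\Bigr|\Bigr)\ge\frac{c\,q^2}{1+q^2}.
\]
Since $(1-\hat\kk V)^{-1}=1+(\hat\kk^{-1}-V)^{-1}V$, the function
\[
\mathsf P(q)=\frac{q^2}{1+q^2}(1-\hat\kk(q)V)^{-1}
\]
is bounded on $\R^3\setminus\{0\}$. We show that it has a bounded analytic extension to a tube $|\Im q|\le c$.

The function $\hat\kk$ is analytic in such a tube. There we have $|\pm\ii\omega+\mu-(p\pm\frac q2)^2|\ge c(|\omega|+|p\pm\frac12\Re q|^2)$, and so
\begin{equation}\label{kdec}
\|\hat\kk(q)\|\le C\sum_\omega\frac1{|\omega|(|\omega|+|q|^2)}\le C(1+|q|)^{-7/4}.
\end{equation}
This and compactness give the extension away from $q=0$. The compact operator $\hat\kk(0)V$ has the algebraically simple eigenvalue $1$, as does $K_{\Tc}^{-1/2}VK_{\Tc}^{-1/2}$. Near $q=0$ this eigenvalue continues to an analytic function $\lambda(q)$, and $(1-\lambda(q))(1-\hat\kk(q)V)^{-1}$ is analytic. Rotation invariance implies $1-\lambda(q)=q^2\tilde\lambda(q^2)$ with an analytic $\tilde\lambda$. We have $\tilde\lambda(0)\ne0$ because $\mathsf P$ is bounded for real $q$. Hence $\mathsf P$ is analytic near $0$ as well.

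Finally, $\mathsf P=(1-\hat\yy_1)(1+\hat\kk V)+(\hat\kk V)^2\mathsf P$. By \eqref{kdec} the last term is $O(|q|^{-7/2})$ in the tube. A shift of the contour shows that its inverse Fourier transform is bounded by $C\e^{-c|Z|}$. Thus $\hat{\mathsf p}=\mathsf P-1$ has the required properties.
\end{proof}

We apply $1+\Op(\mathsf p)$ to \eqref{eq} and use
\[
\e^{\ii Z\cdot\Pi}\e^{\ii Z'\cdot\Pi}=\e^{2\ii\Phi(X,X+Z,X+Z+Z')}\e^{\ii(Z+Z')\cdot\Pi}.
\]
By \eqref{flux} and $\|\alpha(X)\|\le Cn(X)$, dropping the phase costs $\cO(h^2n)$. Lemma~\ref{para} then gives $\alpha-\Op(\yy_1)\alpha=\cO(h^2n)$. Next we apply Lemma~\ref{res} and \eqref{first} to the potential $2A$, with $W=0$ and $z=-\mu-1$. This shows that $\Op(\yy_1)\alpha=\tilde\alpha+\cO(h^2n)$, where $\tilde\alpha=(1+\Pi^2)^{-1}\alpha$. We conclude that
\begin{equation}\label{poisson}
\Pi^2\tilde\alpha=\alpha-\tilde\alpha=\cO(h^2n),\qquad\|\tilde\alpha(X)\|\le Cn(X).
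\end{equation}

\subsection{Proof of Theorem \ref{struct}}

Let $m=n^\sharp$. By \eqref{sharp} and Lemma~\ref{hole} we have $m\le Ch$. We claim that the finite number $M=\sup n/m$ is bounded by $C$.

By \eqref{poisson}, $\|(\Pi^2+h^2)\tilde\alpha(X)\|\le U'(X)n(X)$ with $[U']_2\le Ch^2$. Hence $\|\tilde\alpha(\cdot)\|\le\yy_h*(U'n)$. We decompose $\R^3$ into cubes of side $1/h$ and apply H\"older's inequality with the exponents $\frac52$, $2$ and $10$ to $\yy_h$, $U'$ and $n/m$. With \eqref{sharp} this gives
\[
\|\tilde\alpha(X)\|\le Ch^{-2}[U']_2\,[n/m]_{10}\,m(X)\le CM^{4/5}m(X).
\]
Let $2\le\ell\le1/h$. We bound $\varrho(u)$ by the Hilbert--Schmidt norm of $1_u\alpha$ and use Lemma~\ref{point} in the region $|r|>\ell$. This yields
\begin{equation}\label{rho}
\varrho(u)\le\Bigl(\int_{|X-u|\le\ell}\|\alpha(X)\|^2\dd X\Bigr)^{1/2}+C\e^{-c\ell}n(u).
\end{equation}
Any $f=\cO(h^2m)$ obeys $\int_{|X-u|\le\ell}\|f\|^2\le Ch\,m(u)^2$. We apply this to $f=(\alpha-\tilde\alpha)/M$ and obtain
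\[
\varrho\le C\bigl(\ell^{3/2}M^{4/5}+(h^{1/2}+\e^{-c\ell})M\bigr)m .
\]
Since $(1+|\cdot|)^{-8}*m\le Cm$, the same bound holds for $n$. A large fixed $\ell$ and small $h$ give $M\le C$. In particular, $\alpha\prec m$.

By \eqref{poisson}, Lemma~\ref{ell} now applies to $\tilde\alpha$. Since $\kk$ is even, \eqref{eq} becomes
\[
(1-K_{\Tc}^{-1}V)\tilde\alpha=\cO(h^2m).
\]
The Fredholm operator $1-K_{\Tc}^{-1}V$ is bounded below on the orthogonal complement of its kernel $\mathbb C\alpha_*$. With $\Psi(X)=\langle\alpha_*,\tilde\alpha(X)\rangle$ we therefore have $\tilde\alpha-a_\Psi=\cO(h^2m)$. By \eqref{poisson}, $(\Psi,m)$ is a regular pair and $\alpha-a_\Psi=\cO(h^2m)$. We insert this into \eqref{rho} and find, for $q=2,4$,
\[
\|m\|_q\le C\|\varrho\|_q\le C\ell^{3/2}\|\Psi\|_q+C(h^{1/2}+\e^{-c\ell})\|m\|_q .
\]
The last term can be absorbed, which completes the proof. \qed

\section{The Lower Bound and Proof of Theorem \ref{T2}}\label{S6}

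\subsection{Conclusion of the proof of Theorem \ref{T1}}

Let $\Gamma$ be a minimizer. If $\alpha=0$ we put $\Psi=0$, and otherwise we take $\Psi$ from Theorem~\ref{struct}. Then $\|\Psi\|_\infty\le Ch$, and $\sigma=\alpha-a_\Psi$ obeys $\|\sigma\|_2\le Ch^2\|\Psi\|_2$ by \eqref{slow}. From \eqref{rep} and \eqref{tr4} we get
\[
\FB(T)\ge\cE_\tau(\Psi)-Ch^4\|\Psi\|_2^2\ge\EGL(\tau+C'h^4).
\]
Together with Section~\ref{upper}, this proves all claims of Theorem~\ref{T1}. \qed

\subsection{Temperatures close to \texorpdfstring{$\Tc$}{Tc}}

\begin{lem}\label{near}
There is $h_1>0$ such that the following holds for $h_1$-weak fields and $J=\{\Tc(1-\tau):|\tau|\le h_1^2\}$. Let $T,T'\in J$, and let $\cF_T$ have a minimizer with $\alpha\ne0$. If $T'\le T$, then $\cQ_{T'}(V\alpha)<0$. If $T'>T$ and $\cQ_{T'}(V\alpha)\ge0$, then $\|\alpha\|_2^2\le C(T'-T)$.
\end{lem}

\begin{proof}
We apply Theorem~\ref{struct} with $h=h_1$ and put $u(T')=\langle V\alpha,L_{T'}V\alpha\rangle$. By \eqref{tr1},
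\[
u(T')=\bigl(I(T',\mu,0)+O(h_1^2)\bigr)\|\Psi\|_2^2\qquad\text{for }T'\in[\Tc/2,2\Tc].
\]
The Matsubara sum shows that the first two derivatives of $T'\mapsto L_{T'}$ are bounded in norm. A difference quotient with step $h_1$ thus gives $u'=(-\Lambda_2/\Tc+O(h_1))\|\Psi\|_2^2$ on $J$.

Let $\cN=\cN(\Delta)=\alpha-L_TV\alpha$ and $\xi=L_{T'}V\alpha-\alpha$. Expanding $\langle\xi,V\xi\rangle$, we see that
\[
\cQ_{T'}(V\alpha)=\langle V\alpha,\cN\rangle+u(T)-u(T')-\langle\xi,V\xi\rangle .
\]
By Lemma~\ref{local}, we have $\|\xi\|_2^2\le C|T-T'|^2\|\Psi\|_2^2+C\|m\|_6^6$ and $\langle V\alpha,\cN\rangle=-\frac14\langle\Delta,N_T(\Delta)\rangle+O(\|m\|_6^6)$. We replace the four factors $\Delta$ by $\Delta_\Psi$, one at a time. By cyclicity of the trace and Section~\ref{S42}, each error is a pairing of $\Delta-\Delta_\Psi$ with a kernel $\prec m^3$. It is therefore at most $Ch_1^2\|m\|_4^4$. Now \eqref{tr3} and $\|m\|_6^6\le Ch_1^2\|m\|_4^4\le Ch_1^2\|\Psi\|_4^4$ yield
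\[
\cQ_{T'}(V\alpha)=-\bigl(2\Lambda_3+O(h_1^2)\bigr)\|\Psi\|_4^4+(T'-T)\bigl(\Lambda_2/\Tc+O(h_1)\bigr)\|\Psi\|_2^2 .
\]
Both claims follow for small $h_1$, because $0<\|\alpha\|_2\le C\|\Psi\|_2\le C\|\Psi\|_4$.
\end{proof}

\subsection{Low temperatures}

\begin{lem}\label{low}
Let $T_1<\Tc$. If the fields and the lattice are as in Theorem~\ref{T2} and $h$ is small, depending on $T_1$, then $\FB(T)<0$ for $0\le T\le T_1$.
\end{lem}

\begin{proof}
\emph{Step 1.} We claim that $\Fn(A,W,T)\ge\Fn(0,0,T)-o(1)$ as $h\to0$, uniformly in $0\le T\le T_1$. Fix $\varepsilon>0$. For $T\ge\varepsilon$ the density of the normal state is bounded, by the diamagnetic inequality for the heat kernel, so removing $W$ costs $C_\varepsilon h^2$. Removing $A$ costs $C_\varepsilon h^4$ by Lemma~\ref{landau} below with $\B_1=0$; that lemma uses only Section~\ref{S41}. For $T<\varepsilon$ we use that $\Fn$ decreases in $T$ and that $\Fn(0,0,\cdot)$ is continuous at $0$. Letting $\varepsilon\to0$ proves the claim.

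\emph{Step 2.} By \cite{HHSS} and compactness, there are $e_0>0$ and finitely many translation-invariant states such that, for each $T\le T_1$, one of them has field-free energy at most $\Fn(0,0,T)-3e_0$. Call it $\Gamma$. Let $0\le\varphi\le1$ be smooth and supported in a cube of side $\ell$, with $|\nabla\varphi|\le C$ and $\varphi=1$ at distance at least $1$ from the boundary. Put
\[
\Gamma^\ell=\varphi\Gamma\varphi+(1-\varphi^2)\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
Since $-x\ln x$ is operator concave, the total entropy of $\Gamma^\ell$ is at least $\int\varphi^2$ times the entropy density of $\Gamma$. The other terms of its total free energy equal $\ell^3$ times the corresponding densities, up to $o(\ell^3)$. We fix $\ell$ so large that the total field-free energy of $\Gamma^\ell$ is at most $\ell^3(\Fn(0,0,T)-2e_0)$.

The convex cell $Q$ contains a ball of radius $1/(2h)$. Hence disjoint cubes of side $\ell$ fill it up to a fraction $C\ell h$. In the cube with center $y$ we place a copy of $\Gamma^\ell$, gauge transformed by $\e^{\ii\phi(\cdot,y)}$. We leave the rest of $Q$ empty and extend the state by \eqref{per}. Each copy sees the vector potential $A_y$, whose $L^2$-norm on the cube is at most $C\ell h^{1/2}$ by \eqref{radial}. As $\Gamma^\ell$ has a bounded density, the fields change its energy by $o(1)$. For small $h$ the resulting state has $\cF_T\le\Fn(0,0,T)-e_0$, and Step~1 concludes the proof.
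\end{proof}

\subsection{Conclusion}

We fix $h_1$ and $J$ as in Lemma~\ref{near} and let $h\le h_1$ be small. By Lemma~\ref{low}, $\FB(T)<0$ for $T\le\min J$. By \eqref{ent} and Proposition~\ref{eig}\,(b), $\Gamma_0$ is the only minimizer for $T\ge\max J$.

At any $T>0$, linear instability implies $\FB(T)<0$. Indeed, by density there is a bounded $\Delta$, compactly supported in $r$, with $\cQ_T(\Delta)<0$. Then $\cJ(s\Delta)=\frac14s^2\cQ_T(\Delta)+O(s^4)$ by \eqref{J} and \eqref{j}, with a constant depending on $T$ and $\Delta$. In view of Lemma~\ref{near}, the following statements are therefore equivalent for $T\in J$:
\begin{enumerate}[(i)]
\item the normal state is linearly unstable;
\item $\FB(T)<0$;
\item there is a minimizer with $\alpha\neq0$.
\end{enumerate}
The set of these temperatures is open in $J$ by (i). By Lemma~\ref{near} it contains, with each $T$, all smaller $T'\in J$. It contains $\min J$ but not $\max J$. Hence it equals $[\min J,T_*)$ for some $T_*\in J$. This proves (a), (b) and (c).

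To locate $T_*$, we test $\Pi^2$ with the gauge-periodic extension of $\e^{2\ii\phi(X,0)}\varphi(hX)$, where $\varphi$ is a fixed smooth function supported in the ball of radius $\frac12$. By \eqref{radial} this gives $|\tau_{\rm c}|\le C_1h^2$. We apply \eqref{main} with $(C_1+1)^{1/2}h$ in place of $h$. It shows that $\FB<0$ at $\tau=\tau_{\rm c}+Ch^4$ and $\FB=0$ at $\tau=\tau_{\rm c}-Ch^4$. Thus $|T_*-\Tc(1-\tau_{\rm c})|\le Ch^4$.

For $T\in J$, part (d) is Lemma~\ref{near} with $T'=T_*$. For $\Tc/2\le T\le\min J$ it follows from Lemma~\ref{point} and $T_*-T\ge c$. This proves Theorem~\ref{T2}. \qed

\section{The Self-Generated Field and Proof of Theorem \ref{T3}}\label{S7}

\subsection{The free energy of the normal state}

\begin{lem}\label{landau}
Let $T$ lie in a compact subset of $(0,\infty)$, on which $C$ may depend. For every $A$ as in \eqref{A} and every decomposition $\B=\B_1+\B_2$ with a periodic $\B_1\in H^1_{\rm loc}\cap L^\infty$,
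\[
\bigl|\Fn(A,0,T)-\Fn(0,0,T)-\chi_T\|\B\|_2^2\bigr|\le C\bigl(\|\B_2\|_2^2+\|\nabla\B_1\|_2^2+\|\B_1\|_\infty^2\|\B\|_2^2\bigr).
\]
\end{lem}

\begin{proof}
Let $f(z)=-T\ln(1+\e^{-z/T})$. We represent $f(\hh)$ by Cauchy's formula along the boundary of $\{\Re z>-|\mu|-1,\ |\Im z|<T+(\Re z)_+\}$. On this contour $f$ decays exponentially and Section~\ref{S41} applies. Since $\B$ is continuous, \eqref{exact} shows that $f(\hh)$ has a continuous kernel, so its trace is the mean of the diagonal. Moreover $\tilde g_1^z(x,x)=0$, because $\nabla g^z(w-x)\cdot A_x(w)=0$. Hence
\begin{equation}\label{Fn}
\Fn(A,0,T)-\Fn(0,0,T)=\oint\frac{\dd z}{2\pi\ii}f(z)\fint_Q\dd x\,\Bigl(\langle S_x^{\bar z},S_x^z\rangle+\langle\pi\cdot S_x^{\bar z},G^z\,\pi\cdot S_x^z\rangle\Bigr).
\end{equation}

To estimate the second term, we write $A_x(x+v)=\frac12\B_1(x)\wedge v+A'_x(v)$. The norm $\|\cdot\|_2$ of $x\mapsto A_x'(v)$ is at most $|v|\|\B_2\|_2+|v|^2\|\nabla\B_1\|_2$. We split $S_x^z=S''_x+S'_x$ accordingly. The vector field $v\mapsto(\B_1(x)\wedge v)g^z(v)$ is divergence-free, and so $\pi\cdot S''_x=A_x\cdot S''_x$. By \eqref{CT} with weight $1$ and by \eqref{flux}, the second term is bounded by
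\[
C\fint_Q\bigl(\|S'_x\|^2+\|A_x\cdot S_x''\|^2\bigr)\dd x\le C\bigl(\|\B_2\|_2^2+\|\nabla\B_1\|_2^2+\|\B_1\|_\infty^2\|\B\|_2^2\bigr).
\]

The first term equals $\int g^z(v)^2\fint_Q|A_x(x+v)|^2\dd x\dd v$, and
\[
\fint_Q|A_x(x+v)|^2\dd x=\frac14\|\B\wedge v\|_2^2-\frac12\int_0^1\!\!\int_0^1tt'\,\bigl\|(\B(\cdot+tv)-\B(\cdot+t'v))\wedge v\bigr\|_2^2\dd t\dd t' .
\]
The double integral is at most $C(|v|^2\|\B_2\|_2^2+|v|^4\|\nabla\B_1\|_2^2)$. The remaining part contributes $\|\B\|_2^2$ times
\[
\frac16\int|v|^2g^z(v)^2\dd v=\frac{(-z-\mu)^{-3/2}}{96\pi}=\frac1{48\pi^2}\int_\R\frac{\dd s}{(z+\mu-s^2)^2}.
\]
Its contour integral against $f$ is $(48\pi^2)^{-1}\int f'(s^2-\mu)\dd s=\chi_T$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Put $\kappa'=\kappa+\chi_{\Tc}$, and let $\mathcal E(\psi,A)=\cE_D(\psi)+\kappa'\|\curl A\|_2^2$ on the lattice $\cL_1$. We allow $A_{\rm per}\in H^1_{\rm loc}$ and denote the infimum by $E$. After a gauge transformation, $A_{\rm per}$ is divergence-free and its mean lies in a bounded set. The direct method and elliptic regularity then provide a smooth minimizer. Hence $E$ is the infimum on the right side in Theorem~\ref{T3}. The left side is the infimum over $A\in\mathcal A_h$ of
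\[
\mathcal T(A)=\FB(T)+\Fn(A,0,T)-\Fn(0,0,T)+\kappa\|\B\|_2^2 .
\]
The rescaling $(\psi,A)\mapsto(h\psi(h\,\cdot),hA(h\,\cdot))$ multiplies the GL energy and the field energy by $h^4$. We also note that $\chi_T=\chi_{\Tc}+O(h^2)$. In this proof $C_0$ depends only on $V$ and $\mu$, while $C$ may depend on all fixed data.

\emph{Upper bound.} We choose $A$ as the rescaled potential of a minimizer of $\mathcal E$. Then $\|\B\|_\infty\le Ch^2$ and $\|\nabla\B\|_2\le Ch^3$. Theorem~\ref{T1} and Lemma~\ref{landau} with $\B_1=\B$ give $\mathcal T(A)\le h^4E+Ch^6$.

\emph{Lower bound.} By \eqref{crude} and Lemma~\ref{landau} with $\B_1=0$,
\[
\mathcal T(A)\ge(\kappa-C_0)\|\B\|_2^2-Ch^4 .
\]
For $\kappa\ge C_0+1$ we may therefore assume that $\|\B\|_2\le Ch^2$. A ball of radius $1/h$ meets at most $C$ cells, so the field is $Ch$-weak and Theorem~\ref{T1} applies. Let $A'\in\mathcal A_1$ be the potential whose rescaling is $A$, and let $\psi$ minimize $\mathcal E(\cdot,A')$. By Section~\ref{upper} and Lemma~\ref{ell},
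\[
\|\psi\|_\infty+\|(p+2A')\psi\|_4\le C .
\]

We keep $\psi$ fixed and minimize the quadratic functional $a\mapsto\mathcal E(\psi,A'+a)$ over periodic divergence-free $a\in H^1_{\rm loc}$ of mean zero. The minimizer satisfies
\begin{equation}\label{gain}
\mathcal E(\psi,A')\ge\mathcal E(\psi,A'+a)+\kappa'\|\curl a\|_2^2\ge E+\kappa'\|\curl a\|_2^2 .
\end{equation}
In particular, $\|a\|_6\le C\|\curl a\|_2\le C$. Let $\B'=\curl(A'+a)$. The Euler--Lagrange equation says that $-\kappa'\curl\B'$ is the divergence-free, mean-zero part of $2\Lambda_0\Re[\overline\psi(p+2A'+2a)\psi]$. This current is bounded in $L^4$. Elliptic regularity on the torus gives $\|\B'\|_{W^{1,4}}\le C$, and hence $\|\B'\|_\infty\le C$.

We apply Lemma~\ref{landau} with $\B_1=h^2\B'(h\,\cdot)$, so that $\|\B_2\|_2=h^2\|\curl a\|_2$. With Theorem~\ref{T1} we obtain
\[
\mathcal T(A)\ge h^4\mathcal E(\psi,A')-C_0h^4\|\curl a\|_2^2-Ch^6 .
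\]
By \eqref{gain} and $\kappa'\ge C_0$, the right side is at least $h^4E-Ch^6$. \qed

\appendix
\section{Estimates on the Spectrum of \texorpdfstring{$K_T(\hh)-V$}{KT(h)-V}}\label{app}

The partial fraction expansion of $\tanh$ gives
\begin{equation}\label{Kinv}
K_T(\hh)^{-1}=2T\sum_\omega\frac\ii\omega\,G^{\ii\omega}.
\end{equation}
In particular, the convolution kernel of $K_{\Tc}^{-1}$ belongs to $L^1\cap L^2$ with the weight $\e^{c|\cdot|}$. Split $V=V_1+V_2$, where $V_1$ has compact support and $\|V_2\|_\infty$ is small. Then the series $\alpha_*=\sum_{j\ge0}(K_{\Tc}^{-1}V_2)^jK_{\Tc}^{-1}V_1\alpha_*$ converges in $L^\infty$ with this weight. This is the decay of $\alpha_*$ used above.

\begin{prop}\label{eig}
\begin{enumerate}[(a)]
\item For arbitrary fields there is a periodic function $U\ge0$ with
\[
[U]_2\le C([\B]_2+\|W\|_\infty),\qquad\|U\|_2\le C(\|\B\|_2+\|W\|_\infty),
\]
such that $K_T(\hh)-V_y\ge-U(y)-2(\Tc-T)_+$ for all $y$ and all $T>0$.
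\item Let $\Tc<T_1\le2\Tc$. If the fields are $h$-weak and $h$ is small, depending on $T_1$, then $K_T(\hh)-V_y\ge0$ for all $y$ and all $T\ge T_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $0\le\partial_TK_T(E)\le2$, it suffices to take $T=\Tc$ in (a) and $T=T_1$ in (b). Put
\[
K^{y}=\e^{-\ii\phi(\cdot,y)}K_T(\hh)\e^{\ii\phi(\cdot,y)},\qquad
u(y)=\bigl\|\bigl((K^y)^{-1}-K_T^{-1}\bigr)\e^{-c|\cdot-y|}\bigr\|_{\rm HS},
\]
with $c$ so small that $\e^{c|\cdot|}\alpha_*\in L^2$. By \eqref{Kinv}, the difference of the inverses has the kernel
\[
2T\sum_\omega\frac\ii\omega\bigl(\e^{\ii\Phi(y,x,x')}\hat G^{\ii\omega}(x,x')-g^{\ii\omega}(x-x')\bigr).
\]
We fix $x-y$ and $x'-y$ and apply Lemma~\ref{res} and \eqref{first} in the variable $y$. Since $\sum_\omega|\omega|^{-1}\|Y_{\ii\omega}\|<\infty$, the function $u$ obeys the two bounds claimed for $U$.

Let $\lambda_1(y)\ge\lambda_2(y)$ be the two largest min-max values of the compact operator $K_T(\hh)^{-1/2}V_yK_T(\hh)^{-1/2}$, and let $\lambda_j^0$ be their values without fields. We claim that for $|y-y'|\le1$ and $\ell\ge1$
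\begin{equation}\label{cont}
|\lambda_j(y)-\lambda_j^0|\le C\ell^{-2}+C_\ell\,u(y')^{1/2}.
\end{equation}
Let $\varphi$ be the indicator function of the ball of radius $\ell$ around $y$. Replacing $V_y$ by $\varphi V_y$ costs $C\ell^{-2}$. The resulting operator has the same nonzero eigenvalues as $M^{1/2}V_yM^{1/2}$, where $M=\varphi(K^{y'})^{-1}\varphi$. With $M_0=\varphi K_T^{-1}\varphi$ we have $\|M^{1/2}-M_0^{1/2}\|^2\le\|M-M_0\|\le C_\ell u(y')$, and \eqref{cont} follows.

In case (b) we have $\lambda_1^0<1$. Since $\int_{|y'-y|\le1}u^2\le Ch$, there is a point $y'$ in this ball with $u(y')\le Ch^{1/2}$. Hence $\lambda_1(y)<1$ for small $h$, which proves (b).

In case (a) we have $\lambda_2^0<\lambda_1^0=1$. By \eqref{cont} there is $\varepsilon>0$ such that $u(y)\le\varepsilon$ implies $\lambda_2(y)\le1-c$. For such $y$ let $t=t_*(\cdot-y)$ and $v=(K^y)^{-1/2}t$. Then $\|v\|\ge c\|(K^y)^{-1}t\|\ge c(1-Cu(y))$, and
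\[
\bigl((K^y)^{-1/2}V_y(K^y)^{-1/2}-1\bigr)v=(K^y)^{-1/2}V_y\bigl((K^y)^{-1}-K_{\Tc}^{-1}\bigr)t
\]
has norm at most $Cu(y)$. So there is an eigenvalue within $Cu(y)$ of $1$. For small $\varepsilon$ it must be $\lambda_1(y)$. Therefore $V_y\le(1+Cu(y))K_{\Tc}(\hh)$, which gives $K_{\Tc}(\hh)-V_y\ge-Cu(y)\|V\|_\infty$. If $u(y)>\varepsilon$, a bound of the same form follows from $K_{\Tc}(\hh)\ge0$. This proves (a) with $U=Cu$.
\end{proof}

\end{document}
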